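\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dy}{\mathbb{E}_{\mathrm{Dyson}}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sh}{Sh}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{Steps of the Ising crystal and\\ Dyson's Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
 \maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}

Next to a facet, the surface of a crystal is a staircase of wide terraces
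separated by steps of atomic height. Surface physicists model the steps by
free fermions, and so predict that the terrace widths are distributed like
the eigenvalue spacings of a random Hermitian matrix \cite{JEB}. The stepped
surfaces whose limit shapes were found by Kenyon and Okounkov \cite{KO} are
exactly free fermionic. They describe the Ising crystal at zero temperature.
At positive temperature the surface acquires islands and overhangs, the
steps interact by many-body forces of no evident sign, and the exact
formulas are lost.

We prove the prediction for the three-dimensional Ising model at every
sufficiently low positive temperature. As the slope of the interface tends
to zero, in any direction, the steps converge jointly to the bulk limit of
Dyson's Brownian motion. This holds under \emph{arbitrary boundary
conditions}, wherever the interface is macroscopically planar with a small
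nonzero slope. The limit is identified as the unique minimizer of an entropy.

\subsection{Steps}

Write points of $\Z^3$ as $(t,x,z)$, and think of $t$ as time and $z$ as
height. A configuration $\sigma$ of spins $\pm1$ receives a factor
$e^{-\beta}$ for each pair of unequal neighbors. Throughout,
$\beta\ge\beta_0$ is fixed, where $\beta_0$ is a large absolute constant.

Up to lattice symmetries, a plane through the origin that makes a small
nonzero angle with a coordinate plane has the form
$$
z=\frac{x-st}{L}\,,\qquad |s|\le 1\,,\quad L\gg1\,.
$$
Let $\eta$ be the configuration equal to $+1$ on and below this plane and to
$-1$ above it. We call $\{z=j\}$ the $j$th \emph{layer} and
$\{(t,x,j)\}_{x}$ the \emph{row} $(t,j)$. The \emph{clean row} with position
$X$ has spins $-1$ for $x\le X$ and $+1$ for $x>X$. The rows of $\eta$ are
clean, with positions $st+jL+O(1)$.

For any configuration in a box, let $X_j(t)$ be the position of the clean
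row of the same length that differs from the row $(t,j)$ at the fewest
sites. We take the leftmost in case of a tie, and put $X_j(t)=0$ if the row
misses the box. The function $X_j$ is the $j$th \emph{step}.

Let $\tau(s)$ be the free energy, per unit of $t$, of a single step of
direction $s$ on a horizontal interface; see \eqref{tau}. We will see that
$D=1/\tau''(s)$ is positive and finite. The steps seen from $(t,j)$ are
rescaled by
\begin{equation}\label{resc}
x_k(u)=\frac{X_{j+k}(t+d)-X_j(t)-sd}{L}\,,\qquad d=\lfloor uL^2/D\rfloor\,,
\end{equation}
where $k\in\Z$ and $u\in\R$. An \emph{observable} is a bounded Lipschitz
function $f$ of finitely many $x_k(u)$. We write $\av{f}_\sigma$ for its
average over all $(t,j)$ such that $(t,st+jL,j)$ lies in the box.

\subsection{Dyson's Brownian motion}

Consider $n$ particles on a circle of length $n$, in equilibrium under the
dynamics \cite{Dy}
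\begin{equation}\label{dbm}
dx_k=dB_k+\sum_{l\ne k}\frac{\pi}{n}\cot\frac{\pi(x_k-x_l)}{n}\,du\,.
\end{equation}
Lift them to ordered paths in $\R$ with $x_{k+n}=x_k+n$ and $x_0(0)=0$. The
limit as $n\to\infty$ will be called the \emph{Dyson ensemble}. It is the
determinantal process with the extended sine kernel, see e.g.\ \cite{KT},
viewed from one of its particles.

\begin{Theorem}\label{t1}
For every observable $f$ and $\alpha>0$ there is $L_0$ such that the
following holds for $L\ge L_0$, $|s|\le1$ and all sufficiently large $N$.
For the Ising model in $[1,N]\times[1,N^2]\times\Z$ with boundary condition
$\eta$,
$$
\mathbb P\big(\,|\av{f}_\sigma-\Dy f|>\alpha\,\big)\le\exp(-L^{-4}N^3)\,.
$$
\end{Theorem}

Here the vertically infinite box is understood as a limit of finite ones.
The equilibrium law of \eqref{dbm} is that of the eigenvalues of a random
unitary matrix, so Theorem \ref{t1} contains the law of terrace widths.

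\begin{Corollary}
As $N\to\infty$ and then $L\to\infty$, the empirical distribution of the
widths $(X_{j+1}(t)-X_j(t))/L$ converges in probability to the GUE spacing
distribution, whose density is
$$
\frac{d^2}{dg^2}\,
\det\left(1-\frac{\sin\pi(x-y)}{\pi(x-y)}\right)_{L^2(0,g)} .
$$
\end{Corollary}

\subsection{Arbitrary boundary conditions}

Surround each site by a closed unit cube. The faces between unequal spins
are \emph{plaquettes}, and the connected components of their union are
\emph{contours}. For a configuration $\sigma$ in $Q=[-R,R]^3\cap\Z^3$, let
$\bar\sigma$ be obtained by erasing all contours that do not reach the
boundary of the solid cube.

\begin{Theorem}\label{t2}
For every observable $f$ and $\alpha>0$ there is $L_0$ such that the
following holds for $L\ge L_0$, $|s|\le1$ and all sufficiently large $R$.
For the Ising model in $Q$ with any boundary condition, the probability that
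both
$$
\#\{v\in Q:\bar\sigma_v\ne\eta_v\}\le L^{-7}R^3
\qquad\text{and}\qquad
|\av{f}_{\bar\sigma}-\Dy f|>\alpha
$$
is at most $\exp(-L^{-4}R^2)$.
\end{Theorem}

The first condition is macroscopic. It describes how a limit shape looks in
a small cube around a point with the given tangent plane. By the Markov
property the theorem applies to a cube inside any larger system, and no
knowledge of the global shape is needed.

Both theorems concern statistics averaged over position, and the slope tends
to zero after the thermodynamic limit. We do not treat the outermost steps
of a facet, or ensembles with fixed magnetization.

\subsection{Variational principle}

A \emph{stationary ensemble} is a random family of continuous functions
$x_k:\R\to\R$, $k\in\Z$, with $x_k\le x_{k+1}$ and $x_0(0)=0$, whose law is
invariant under all shifts $x_k(u)\mapsto x_{k+j}(u+v)-x_j(v)$. Its
\emph{mean gap} is $\E x_1(0)$. Let $\mathbf Q_{n,T}$ be the law of the
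increments $x_k(u)-x_k(0)$, $1\le k\le n$, $0\le u\le T$, and let
$\mathbf W_{n,T}$ be the Wiener measure. With $H(\cdot|\cdot)$ denoting
relative entropy, put
$$
h=\sup_{n,T}\frac{1}{nT}\,H(\mathbf Q_{n,T}\,|\,\mathbf W_{n,T})\,.
$$

\begin{Theorem}\label{t3}
A stationary ensemble with mean gap at most $1$ has $h\ge\pi^2/6$. Equality
holds for the Dyson ensemble and for no other.
\end{Theorem}

The connection with the Ising model is made by sorting. Take an interface
with $m$ steps together with $m-1$ flat interfaces, and sort the $m$ spins
at each site. This produces $m$ interfaces with one step each. Sorting does
not raise the energy and, under a suitable coupling, does not lower the
entropy. We deduce that the entropy of the steps, relative to independent
random walks, is at most the free energy of their interaction. A trial state
bounds the latter by $\pi^2/6$ in the units \eqref{resc}, and Theorem
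\ref{t3} then leaves only one possible limit. The forces between nearby
steps never have to be estimated.

\subsection{Earlier work}

The passage from the Ising crystal to stepped surfaces as $\beta\to\infty$
is due to Cerf and Kenyon \cite{CK}. For stepped surfaces, the steps at a
facet edge were analyzed by Ferrari and Spohn \cite{FS}, and local
statistics under arbitrary boundary conditions were found by Aggarwal
\cite{Ag}.

At positive temperature, Dobrushin \cite{Do} proved the rigidity of the
horizontal interface. Bricmont, El Mellouki and Fr\"ohlich \cite{BEF}
showed that it gives a facet, and Miracle-Sol\'e \cite{MS} determined the
facet from the free energy of one step. Gaussian free field limits for Ising
interfaces are the subject of recent work of Laslier and Lubetzky \cite{LL}.
For weakly interacting dimers, Giuliani, Mastropietro, Renzi and Toninelli
\cite{GMRT} proved the Pokrovsky--Talapov law \cite{PT} and controlled the
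scaling limit near the frozen phase by a fermionic renormalization group.
For a fixed number of planar random-cluster interfaces, convergence to
nonintersecting Brownian bridges is proved in \cite{DA}. We know of no
earlier derivation of bulk random matrix statistics for the Ising model at
positive temperature.

Several of our tools are borrowed. Section \ref{s_exp} adapts the expansions
of \cite{Do,HKZ,MS}, and the device that makes their weights positive comes
from \cite{DKS,IST}. Monotonicity was used to bound the partition function
of several steps by a product in \cite{BEF,CMT}. Our sorting lemma is an
entropy form of the $2m$ functions theorem \cite{AK,RS}; for entropy proofs
of the four functions theorem see \cite{GRST,MMR}. Convexity in the sense of
optimal transport was used in \cite{EHL} to characterize the sine process at
a fixed time, by a different functional. Section \ref{s_t2} uses cluster
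swapping in the spirit of \cite{Sh}.

\section{Entropy of line ensembles}

\subsection{A spectral bound}

\begin{Lemma}\label{spec}
The bottom $E_n$ of the spectrum of
$-\frac12\sum\partial_k^2+\frac{\pi^2}{3}(y_n-y_1)$ on $\{y_1<\dots<y_n\}$,
with Dirichlet conditions, is at least $\pi^2n/2-O(\sqrt n)$.
\end{Lemma}

\begin{proof}
Extend a test function antisymmetrically to $\R^n$. Divide $\R$ into
intervals of length $\ell=\sqrt n$ and restrict the function to a product of
such intervals. There $\max y-\min y$ is at least $\ell$ times the number of
occupied intervals, minus $2\ell$. By antisymmetry, $k\ge1$ particles in one
interval have kinetic energy at least the sum of the first $k$ Neumann
eigenvalues, which is at least $\pi^2(k-1)^3/(6\ell^2)$. So this interval
contributes at least
$$
\frac{\pi^2}{6}\left(\frac{(k-1)^3}{\ell^2}+2\ell\right)
\ge\frac{\pi^2}{2}\max\left(k-1,\frac{2\ell}{3}\right)
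\ge\frac{\pi^2}{2}\,\frac{k}{1+3/(2\ell)}\,.
$$
Sum over the occupied intervals and subtract $2\pi^2\ell/3$.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

\subsubsection{The lower bound}

For paths $w_1,\dots,w_n$ on $[0,T]$ starting at $0$, put
$$
F(w)=\frac{\pi^2}{3}\sum_{k<n}\int_0^T
\Big[(w_{k+1}-w_k)(u)-\min_{[0,T]}(w_{k+1}-w_k)\Big]\,du\,.
$$
The brackets are the smallest gaps of an ordered family with increments $w$.
The functional $F$ is convex. Define a probability measure by
$\mathbf P_{n,T}=z_T^{-1}e^{-F}\,\mathbf W_{n,T}$.

Let $\mathcal H$ be the operator of Lemma \ref{spec} with the center of mass
removed. It acts on functions of the gaps and its spectrum starts at $E_n$.
Integrating the Feynman--Kac formula over the initial gaps gives
$$
z_T=(\pi^2T/3)^{n-1}\,(1,e^{-T\mathcal H}1)\,.
$$
The case $T=2$ shows that $e^{-\mathcal H}1$ is square integrable. Hence
$\log z_T\le-TE_n+o(T)$. For a stationary ensemble with mean gap at most $1$
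we have $\E F\le\pi^2nT/3$, and therefore
\begin{equation}\label{def}
0\le\limsup_{T\to\infty}\frac{H(\mathbf Q_{n,T}|\mathbf P_{n,T})}{nT}
\le h-\frac{\pi^2}{6}+O(n^{-1/2})\,.
\end{equation}
This proves $h\ge\pi^2/6$.

\subsubsection{Uniqueness}

Suppose two such ensembles have $h=\pi^2/6$. Fix $\delta>0$, let
$T\in\delta\Z$, and consider the vector of the $nT/\delta$ increments over
the time grid of mesh $\delta$. By Pr\'ekopa's theorem, its law $P$ under
$\mathbf P_{n,T}$ has a log-concave density with respect to independent
Gaussians of variance $\delta$. Such a law satisfies Talagrand's inequality
\cite{BL}: any law $P'$ can be coupled to $P$ with mean square distance at
most $2\delta H(P'|P)$.

By \eqref{def}, the two ensembles can thus be coupled so that the mean
square difference per increment tends to $0$ as $T\to\infty$ and then
$n\to\infty$. By stationarity, any fixed block of increments has the same
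law in both. As $\delta$ is arbitrary, all increments have the same joint
law.

It remains to see that the increments of a minimizer determine its gaps.
Subtract from each gap $x_{k+1}(u)-x_k(u)$ its infimum over $u\in\R$. The
result is a stationary ensemble with the same increments, and it is a
function of them. If its mean gap were less than some $a<1$, the rescaled
paths $x_k(a^2u)/a$ would have mean gap less than $1$ and $h=a^2\pi^2/6$,
which is impossible. So the infima vanish almost surely.

\subsubsection{Existence}

The drift in \eqref{dbm} is $\nabla\log|\psi|$ and the equilibrium density
is $|\psi|^2$, where $\psi$ is the normalized Slater determinant with
momenta $2\pi k/n$, $k=-\frac{n-1}2,\dots,\frac{n-1}2$. Thus
$$
\tfrac12\,\E\big|\nabla\log|\psi|\big|^2=\tfrac12\int|\nabla\psi|^2
=\frac{\pi^2(n^2-1)}{6n}\,.
$$
By Girsanov's theorem, the increments of the $n$ paths on $[0,T]$ have
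relative entropy at most $\pi^2nT/6$. Entropy relative to a product measure
is superadditive, so for $k$ consecutive paths the bound is
$\pi^2nT/(6\lfloor n/k\rfloor)$. Together with the mean gap $1$, this gives
tightness. By lower semicontinuity, every limit point is a stationary
ensemble with mean gap at most $1$ and $h\le\pi^2/6$. So the limit exists
and is the unique minimizer. \qed

\section{Interfaces at low temperature}\label{s_exp}

\subsection{Notation}

Let $V=[1,N]\times[1,N^2]\subset\Z^2$ and $m=\lfloor N^2/L\rfloor-6N$. Let
$a(t,x)$ be the integer $\lfloor(x-st)/L\rfloor-3N$ truncated to $[0,m]$,
and let $a_j$ be its truncation to $[j-1,j]$. The $m$ steps of $a$ stay at
distance at least $2LN$ from the short sides of $V$. We make these functions
independent of $t$ for $t\le0$ and for $t>N$, so that the steps leave $V$ as
half-lines.

A height function $a$ defines the boundary condition $\eta_a$, equal to $+1$
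where $z\le a$ and to $-1$ elsewhere. Let $\mu,\mu_j,\mu_j^\flat$ be the
Ising measures in $V\times\Z$ defined by $a$, by $a_j$ and by the constant
$j$. Let $Z,Z_j,Z^\flat$ be their partition functions, divided by the one
with plus boundary condition. Put
$$
\Delta=\sum_{j=1}^m\log\frac{Z_j}{Z^\flat}-\log\frac{Z}{Z^\flat}\,,
\qquad \cA=\frac{mND}{L^2}\,.
$$
Thus $\Delta$ is the free energy of interaction of the steps and $\cA$ is
their total duration in the units \eqref{resc}.

Asymptotic statements refer to $N\to\infty$ followed by $L\to\infty$, and
are uniform in $s$ and $j$. The symbol $o_N$ refers to the first limit
alone. Implied constants may depend on $\beta$, while $C$ is absolute. The
letters $\eps$ and $K$ denote functions of $\beta$ that tend to $0$ and
(slowly) to $\infty$ as $\beta\to\infty$. They may change from line to line.

\subsection{Walls}

The unbounded contour $I$ is the \emph{interface}, and the other contours
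are \emph{bubbles}. Given $I$, the bubbles form a hard-core gas with
activity $e^{-\beta}$ per plaquette. Let $\bar V$ be the union of the closed
unit squares centered in $V$. The cluster expansion \cite{KP} gives $I$ the
weight
\begin{equation}\label{wI}
\exp\Big(-\beta|I|-\sum_{\cC\cap I\ne\emptyset}\Phi(\cC)\Big)\,,
\qquad|\Phi(\cC)|\le\eps^{|\cC|}\,.
\end{equation}
Here $|I|$ counts plaquettes above $\bar V$, the sum is over connected sets
$\cC$ of such plaquettes, and $\Phi$ is translation invariant. The limit of
infinite height exists by dominated convergence.

The unit squares of the horizontal plane, their edges and their vertices are
\emph{cells}. A \emph{figure} $B$ is a finite connected union of cells, and
$|B|$ is its number of vertices. At most $C^k$ figures with $|B|=k$ contain
a given vertex. A quantity attached to figures in $\bar V$ is \emph{local}
if, for figures that avoid $\partial\bar V$, it is translation invariant and
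independent of $V$.

The \emph{excess} $\chi_b$ of an edge $b\subset\bar V$ is the number of
plaquettes of $I$ projecting onto $b$. For a square it is that number minus
one, which is even. Share each $\chi_b$ equally among the vertices of $b$,
and let $\chi(B)$ be the amount received by the vertices of $B$. The total
is $\chi(I)=|I|-|V|$. The cells with positive excess form the \emph{singular
set}. Above its complement $I$ is a single horizontal sheet. The singular
set contains the endpoints of the half-lines, because each vertical edge
belongs to an even number of plaquettes.

Interfaces with disjoint singular sets can be \emph{superposed}: near each
point take the one that is singular there, or any one if none is, and raise
it by the sum of the heights of the others. By Dobrushin's decomposition
into walls \cite{Do}, this can be reversed. Any family of components of the
singular set that avoid the half-lines splits off uniquely, as an interface
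with boundary height $0$.

\subsection{Positive weights}

\begin{Lemma}\label{posi}
Give the vertices $q$ of $\bar V$ masses $p_q\ge0$ and let
$p(B)=\sum_{q\in B}p_q$. If $|U_B|\le\eps^{|B|}p(B)$ for all figures
$B\subset\bar V$, then
$$
\exp\sum_BU_B=e^{-c\,p(\bar V)}\sum_{\cB}\prod_{B\in\cB}f_B\,,
\qquad
\sum_{\cB}\prod_{B\in\cB}K^{|B|}f_B\le e^{\eps\,p(\bar V)}\,,
$$
where $\cB$ runs over sets of figures and $0\le c\le\eps$ depends only on
$\beta$. The number $f_B\ge0$ is a local function of $U_B$ and
$(p_q)_{q\in B}$, and vanishes if $p(B)=0$.
\end{Lemma}

\begin{proof}
Let $c=\sum_{B\ni q}\eps^{|B|}$, summed over all figures in the plane. Those
not contained in $\bar V$ contribute at most $(C\eps)^{|B_q|}$, where $B_q$
is a shortest segment from $q$ to $\partial\bar V$. For
$q\in B\subset\bar V$ let $c(B,q)=\eps^{|B|}$, with that contribution added
when $B=B_q$. Then $\sum_Bc(B,q)=c$. Set
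$$
1+f_B=\exp\Big(U_B+\sum_{q\in B}c(B,q)\,p_q\Big)
$$
and expand the product over $B$. The bound follows from
$1+K^{|B|}f_B\le(1+f_B)^{K^{|B|}}$.
\end{proof}

Let $U_B$ be the sum of the terms $-\Phi(\cC)$ in \eqref{wI} for which $\cC$
projects onto $B$, minus the same sum for a horizontal plane. It vanishes if
$\chi(B)=0$. Otherwise $I$ has at most $C|B|\chi(B)$ vertices above $B$, and
$|\cC|\ge|B|/4$. So Lemma \ref{posi} applies with $p=\chi$. Up to a constant
factor, \eqref{wI} becomes a sum over \emph{decorated interfaces} $(I,\cB)$
of the nonnegative weights
$$
w(I,\cB)=e^{-(\beta+c)\chi(I)}\prod_{B\in\cB}f_B\,.
$$
The \emph{support} of $(I,\cB)$ is the union of the singular set and the
figures of $\cB$. Weights multiply when decorated interfaces with disjoint
supports are superposed. The components of the support that meet the
half-lines form the \emph{main part} $\Gamma$, and each of the other
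components is a \emph{defect}. Given $\Gamma$, the defects form a hard-core
gas with activities $w$. We use the letter $\Gamma$ for the support of the
main part as well, and write $\sigma_\Gamma$ for its spin configuration.

\subsection{Counting}

Define the height of a column of spins by moving all its plus spins below
its minus spins. Without bubbles, the heights on the two sides of an edge
$b$ differ by at most $\chi_b$. For the boundary condition $a_j$, there is
therefore a self-avoiding path joining the two half-lines along edges with
$\chi_b\ge1$, with heights $\ge j$ on one side and $<j$ on the other. Call it
a \emph{level line}.

Let $P$ be a level line of length $|P|$ or, for any of our boundary
conditions, the empty set. Put $k_b=\chi_b-1_{b\in P}$ and $k=\sum k_b$. Let
$S$ be the union of the decorations and of the cells with $k_b>0$.

\begin{Lemma}\label{count}
The sum of $K^k\,w$ over all decorated interfaces with given $P$ and $S$ is
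at most $e^{-(\beta-\eps)|P|}\,\eps^{|S|}$.
\end{Lemma}

\begin{proof}
The union $S'$ of the cells with $k_b>0$ has at most $2k$ vertices, and can
be chosen in at most $8^{|S|}$ ways. Explore the connected surface $I$ from
its known part outside $\bar V$, reading the eight spins around each vertex
reached. Above a vertex outside $S'$ the reading is forced: it shows a unit
step between heights $j-1$ and $j$ if the vertex is on $P$, and a flat sheet
otherwise. At most $Ck$ vertices of $I$ lie above $S'$. So $P,S',k$ leave at
most $C^k$ choices for $I$.

The decorations have at least $|S|-2k$ vertices in total. By Lemma
\ref{posi} they contribute at most $K^{2k-|S|}e^{\eps(|P|+k)}$. Multiply by
$K^ke^{-\beta(|P|+k)}$ and sum over $k$ and $S'$.
\end{proof}

In particular, the defects with support $S$ have total activity at most
$\eps^{|S|}$. A second cluster expansion gives
\begin{equation}\label{second}
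\frac{Z}{Z^\flat}=\sum_\Gamma w(\Gamma)
\exp\Big(-\sum_{B\cap\Gamma\ne\emptyset}\Psi(B)\Big)\,,
\qquad|\Psi(B)|\le\eps^{|B|}\,,
\end{equation}
with local $\Psi$, and likewise for $Z_j$. The exponential is the
probability that the gas of defects avoids $\Gamma$, so it is at most $1$.

\subsection{Noise}

Call a random set of vertical plaquettes, finite in each layer,
\emph{dilute} if it contains any given set $A$ with probability at most
$\eps^{|A|}$. Its \emph{shadow} in a layer is the set of sites enclosed by
its plaquettes in that layer.

The vertical plaquettes of the bubbles and defects form the \emph{noise}. In
each layer they bound the set $\{\sigma\ne\sigma_\Gamma\}$, so this set lies
in their shadow.

\begin{Lemma}\label{dil}
Conditionally on $\Gamma$, the noise is dilute.
\end{Lemma}

\begin{proof}
In a hard-core gas, given objects are present with probability at most the
product of their activities. Let $n$ be the total excess of the defects that
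meet the projection of $A$, plus the total area of the bubbles that meet
$A$. Then $\E K^n\le C^{|A|}$ by Lemma \ref{count} and the Peierls estimate.
If $A$ is part of the noise, then $n\ge|A|$.
\end{proof}

\section{A single step}

\subsection{Renewal structure}\label{s_ren}

Take the boundary condition $a_j$ and apply Lemma \ref{posi} to the
exponential in \eqref{second}, with $p_q=1_{q\in\Gamma}$. This writes
$Z_j/Z^\flat$ as a sum of nonnegative weights, still denoted $w$, of
\emph{dressed steps}: main parts with a second family of decorations. We
include the new figures in the support and in $S$. Lemma \ref{count} remains
true, since its proof only acquires a factor $e^{\eps(|P|+|S|)}$.

The \emph{size} of a dressed step is its excess plus the number of vertices
in its support. By Lemma \ref{count} with $P$ empty, the dressed steps of
size greater than $LN$ have total weight at most $e^{-LN}$. The others do
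not reach the short sides of $V$.

An integer $t\in[1,N]$ is a \emph{cut} if the line $\{t\}\times\R$ meets the
support in one point, and that point lies on an edge of excess $1$ and in no
decoration. The cuts divide the step into \emph{inner pieces} and at most
two \emph{end pieces}, and the weight is the product of their weights.
Pieces can be concatenated freely, and by locality the inner pieces have
translation invariant weights. A piece $\omega$ has a size $|\omega|$ and a
displacement $(T,X)$. Lemma \ref{count} holds for pieces, with the
exploration started from the cuts.

An inner piece is \emph{simple} if $T=1$ and it consists of its level line
alone. There is one for each $X\in\Z$. Its weight is
$e^{-\beta_*(1+|X|)}$, where $\beta\le\beta_*\le\beta+\eps$.

\begin{Lemma}\label{gap}
Let $\lambda\le\beta+1$ and $|\kappa|\le\beta-\frac14$. The sum of
$w(\omega)\,e^{\lambda T+\kappa X+|\omega|/20}$ over non-simple inner pieces
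is at most $\eps$. The sum over end pieces is $O(1)$.
\end{Lemma}

\begin{proof}
Suppose the level line $P$ has $b$ edges going backwards in $t$, and $y$
edges in the $x$ direction. Then $|P|=T+2b+y$ and $|X|\le y$. By Lemma
\ref{count}, the pieces with given $P$ and $S$ contribute at most
$Ce^{2T-y/8}\eps^{b+|S|}$.

Every integer time inside the piece is crossed by $S$ or by a backward edge,
as otherwise it would be a cut. Hence $b+|S|\ge\max(1,T-1)$ for a non-simple
inner piece, and we may extract a factor $\eps^{T/4}$, leaving
$\eps^{(b+|S|)/2}$. Each component of $S$ meets $P$, so the sum over $S$ is
at most $e^{\eps|P|}$. Summing over the runs of $P$ in the $x$ direction and
the order of its other edges gives $C^{T+2b}$. The sum over $b$ and $T$ is
then at most $\eps$. For end pieces we still have $b+|S|\ge T-1$, and the
same sum converges.
\end{proof}

For $|\kappa|\le\beta-\frac12$ there is consequently a unique
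$\lambda(\kappa)\le\beta_*$ for which $w\,e^{\lambda T+\kappa X}$ is a
probability law on inner pieces. Under it $\E e^{|\omega|/20}=O(1)$.
Implicit differentiation gives
$$
-\lambda'=\frac{\E X}{\E T}\,,\qquad
-\lambda''=\frac{\E(X+\lambda'T)^2}{\E T}>0\,.
$$
At $\kappa=\pm(\beta-\frac12)$, the first ratio tends to
$\pm1/(e^{1/2}-1)$ as $\beta\to\infty$, and this exceeds $1$ in absolute
value. We can therefore choose $\kappa$ with $-\lambda'=s$. Put
$\tau(s)=\lambda+\kappa s$, so that $D=1/\tau''=-\lambda''$.

A concatenation of independent pieces with this law will be called the
\emph{walk}. Under the scaling \eqref{resc} it converges to standard
Brownian motion, uniformly in $s$, by Donsker's theorem.

Tilting all pieces by $e^{\lambda T+\kappa X}$ multiplies the weight of each
dressed step by $e^{\tau N+O(1)}$. The walk hits a given point at
displacement $(N-1,sN+O(1))$ with probability $e^{-o_N(N)}$: use the law of
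large numbers and finish with simple pieces. With Lemma \ref{gap}, this
gives
\begin{equation}\label{tau}
Z_j/Z^\flat=e^{-\tau(s)N+o_N(N)}\,.
\end{equation}
It also gives the following comparison. Outside an event of
$\mu_j$-probability at most $e^{-N/(40L)}$, the dressed step has size at most
$LN$ and its end pieces have size at most $N/L$. There, its law is at most
$e^{o_N(N)}$ times a mixture, over the end pieces, of the laws of the walk
run between them.

\subsection{A trial state}

Let $\cF$ be the event that the main part stays within vertical distance
$2r$ of the graph of $a$, where from now on
$$
r=\lceil L^{1/4}\rceil\,.
$$

\begin{Proposition}\label{trial}
We have $\Delta-\log\mu(\cF)\le\big(\pi^2/6+o(1)\big)\,\cA$.
\end{Proposition}

\begin{proof}
Fix $n$. Divide the steps into groups of $n$ and give each group its own
strip of width $nL$. In rescaled coordinates a group has to remain in the
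simplex $\frac12<y_1<\dots<y_n<n+\frac12$, where the lowest Dirichlet
eigenvalue of $-\frac12\sum\partial_k^2$ is
$$
\lambda_n=\sum_{k=1}^n\frac{\pi^2k^2}{2n^2}=\frac{\pi^2n}{6}+O(1)\,.
$$
Independent Brownian motions started in the cube $|y_k-k|\le\frac1{10}$ stay
in the simplex until a time $T\ge1$, and end in the interior of that cube,
with probability at least $c_ne^{-\lambda_nT}$. The event is open. So for
fixed $T$ and large $L$ the bound holds for $n$ walks, with $c_n/2$ in place
of $c_n$. We may require in addition that all pieces have size at most $r$,
and that the walks stay $L^{3/4}$ away from each other and from the sides of
the strip.

Iterate over time blocks, stopping each walk at its first cut after the end
of a block. In the last block use simple pieces to reach the prescribed
endpoints, at a cost independent of $N$, and take undecorated half-edges as
end pieces. An incomplete group costs no more than a full one. We obtain
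$m$-tuples of dressed steps whose products of weights sum to at least
$$
\exp\Big(-\tau mN-\Big(\frac{\lambda_n}{n}+\frac{\log(2/c_n)}{nT}+o(1)\Big)\cA\Big)\,.
$$
These walks move by $O(r^2)$ in time $O(r)$, so their supports are more than
$r$ apart. Their main parts can be superposed, and the result lies in $\cF$.
Its weight in \eqref{second} differs from the product of the weights of the
single steps only through figures that meet two steps. These change the
exponent by $O(|V|e^{-r})=o(\cA)$. Now use \eqref{tau}, and let $T\to\infty$
and then $n\to\infty$.
\end{proof}

\subsection{Sharp rows}\label{s_sharp}

We need a way of locating a step that survives the addition of noise. Fix
$\delta>0$ and an integer lag $d=d(L,s)$ with $dD/L^2\to\delta$. For an
\emph{offset} $t_0\in[1,d]$, consider the times
$$
t_i=t_0+id\,,\qquad 0\le i\le M=\lfloor N/d\rfloor-1\,.
$$
Note that $\cA\sim\delta mM$. All estimates will be uniform in the offset,
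and implied constants may depend on $\delta$. Put $\theta=L^{-1/8}$.

A subset of a row is \emph{sparse near $x$} if it occupies at most $1/20$ of
every interval of length at least $r$ that meets $[x-L^2,x+L^2]$. A row is
\emph{$k$-sharp at $x$} if the set where it differs from the clean row with
position $x$ is a union of $k$ such sets. For $k\le5$, the position of a
$k$-sharp row is within $r$ of $x$, since otherwise moving it to $x$ would
improve the fit.

A sequence of integers $x_0,\dots,x_M$ is \emph{tame} for layer $j$ if
$\sum|x_i-x_{i-1}|\le LN$, where $x_{-1}$ is the position of the $j$th step
of $a$ at time $0$. There are $L^{O(M)}$ tame sequences. A layer is
\emph{$k$-regular} if, for some tame sequence, the row at $t_i$ is $k$-sharp
at $x_i$ for all but $k\theta M$ indices. A layer is \emph{quiet} for a set
of plaquettes if, for every tame sequence, the shadow at $t_i$ is sparse
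near $x_i$ for all but $\theta M$ indices. Changing spins within the shadow
in a quiet layer turns a $k$-regular layer into a $(k+1)$-regular one, with
the same sequence.

\begin{Lemma}\label{quiet}
For a dilute set, the probability that $k$ given layers all fail to be quiet
is at most $L^{-2Mk}$.
\end{Lemma}

\begin{proof}
Within each layer, split the set into connected components and root each at
a vertex. Given roots carry components of given lengths $n_1,n_2,\dots$ with
probability at most $\prod\eps^{n_i}$. A component of length $n$ encloses at
most $n$ sites of a row, all within distance $n$ of its root.

Suppose that sparseness fails at $i$, on an interval containing a point
$x_i'$ with $|x'_i-x_i|\le L^2$. Let $W_i(\ell)$ be the total length of the
components whose root is within their own length of the segment
$\{t_i\}\times[x_i'-\ell,x_i'+\ell]$. Then $W_i(\ell)>\ell/20$ for some
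integer $\ell\ge r$. Let $\ell_i$ be the largest one. By maximality
$W_i(\ell_i)\le\ell_i$, so the roots involved have times in
$J_i=[t_i-\ell_i,t_i+\ell_i]$.

If more than $\theta M$ indices fail, Vitali's lemma selects disjoint
intervals $J_i$ whose triples cover the failing times. As $d\ge r$, the
selected intervals satisfy $\sum\ell_i\ge\theta Mr/7$. Fix their indices,
the points $x_i'$ and the lengths $\ell_i$, and count in $W_i$ only the
roots with times in $J_i$. Different $i$ then involve different roots, so
$$
\E\exp\Big(40\sum W_i(\ell_i)\Big)\le\exp\sum\ell_i\,.
$$
The probability that all $W_i(\ell_i)>\ell_i/20$ is thus at most
$\exp(-\sum\ell_i)$. Summing over the lengths, the indices, the points and
the tame sequences gives
$L^{O(M)}e^{-\theta Mr/14}\le L^{-2M}$, since $\theta r\ge L^{1/8}$.
Different layers also involve different roots, so for $k$ layers the same
computation gives the $k$th power.
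\end{proof}

\subsection{The law of the increments}

Fix a partition of $[-\infty,\infty]$ into finitely many nondegenerate
intervals. The \emph{label} $Y_{j,i}$, $1\le i\le M$, is the interval that
contains
\begin{equation}\label{incr}
\big(X_j(t_i)-X_j(t_{i-1})-sd\big)/L\,.
\end{equation}
Let $\gamma$ denote the law of the labels of independent centered Gaussians
of variance $\delta$, for any number of coordinates.

\begin{Proposition}\label{one}
Under $\mu_j$, layer $j$ is $2$-regular with probability at least
$1-L^{-M}$. Uniformly in $y$, the labels $Y_j=(Y_{j,i})_i$ satisfy
$$
\mu_j(Y_j=y)\le e^{o(M)}\gamma(y)\,.
$$
\end{Proposition}

\begin{proof}
We use the comparison at the end of Section \ref{s_ren}. Its exceptional
event has probability less than $L^{-2M}$, and its factor $e^{o_N(N)}$ is
$e^{o(M)}$. Let $x_i$ be the position of the step at its first cut not
earlier than $t_i$, or its final position if there is no such cut. This
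sequence is tame.

Call $i$ \emph{spoiled} if $t_i$ is within $N/L+1$ of $0$ or $N$, or lies in
the time span of a piece of size greater than $r/50$. At other indices the
row of $\sigma_\Gamma$ is $1$-sharp at $x_i$. A piece of size $\ell>r/50$
spoils at most $51\ell/r$ indices. So if more than $\theta M$ indices are
spoiled, such inner pieces have total size at least $\theta Mr/102$. There
are at most $N$ of them, and for the walk this has probability at most
$$
e^{-c\theta Mr}(1+e^{-cr})^N\le L^{-3M}
$$
with some $c>0$. The first assertion now follows from Lemmas \ref{dil} and
\ref{quiet}.

The events discarded so far have probability at most $L^{-M}\le\gamma(y)$.
Outside them, all but $O(\theta M)$ indices $i$ have the following property:
$i-1$ and $i$ are unspoiled, and \eqref{incr} is within $2r/L$ of
$(x_i-x_{i-1}-sd)/L$. The exceptional indices can be chosen in $e^{o(M)}$
ways. For any other $i$, condition on the walk up to its first cut not
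earlier than $t_{i-1}$. If that cut is within $r$ of $t_{i-1}$, the central
limit theorem bounds the probability that $(x_i-x_{i-1}-sd)/L$ is within
$2r/L$ of the interval $y_i$ by $(1+o(1))\gamma(y_i)$. Multiply these
bounds. The missing factors $\gamma(y_i)$ amount to $e^{o(M)}$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

\subsection{Strategy}

We prove a statement that is stable under changes of measure. In this
section the measures are restricted to the spins in $\Lambda=V\times[1,m]$,
and averages are over $1\le t\le N$, $1\le j\le m$.

\begin{Proposition}\label{main}
Let $\nu$ be laws on $\{\pm1\}^\Lambda$ with $H(\nu|\mu)=o(\cA)$. Then
$$
\E_\nu\av{f}_\sigma\to\Dy f
$$
for every observable $f$. Moreover, $\Delta/\cA\to\pi^2/6$.
\end{Proposition}

The value $\pi^2/6$ is that of the free fermion theory \cite{PT}. We need it
in Section \ref{s_t2}.

Theorem \ref{t1} follows at once. Suppose it fails. Replacing $f$ by $-f$ if
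necessary, the event $\av{f}_\sigma>\Dy f+\alpha$ has probability at least
$\frac12\exp(-L^{-4}N^3)$ along a sequence with $L\to\infty$ and $N$ as large
as we wish. Let $\nu$ be the law conditioned on this event and lowered by
$3N$. The lowered boundary condition differs from $\eta_a$ on $O(LN^2)$
bonds. Hence
$$
H(\nu|\mu)\le L^{-4}N^3+O(LN^2)=o(\cA)\,.
$$
The rows omitted from $\Lambda$ change $\av f_\sigma$ by $o(1)$, so this
contradicts Proposition \ref{main}.

To prove the proposition, we pass to a sequence along which $L\to\infty$,
the errors above are negligible, and $\Delta/\cA\to\Delta_*$. By Proposition
\ref{trial}, $\Delta_*\le\pi^2/6$. We will show that every limit of the steps
is a stationary ensemble with mean gap at most $1$ and $h\le\Delta_*$.

\subsection{Sorting}

\begin{Lemma}\label{sort}
Any law $\nu$ of $\sigma$ can be coupled with configurations
$g_1\le\dots\le g_{m-1}$ of laws $\mu_1^\flat,\dots,\mu_{m-1}^\flat$ so that
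the laws $\nu_j$ of
$$
\sigma_j=\min\big(\max(\sigma,g_{j-1}),\,g_j\big)\,,\qquad
g_0=-1\,,\quad g_m=+1\,,
$$
satisfy
$$
\sum_{j=1}^mH(\nu_j|\mu_j)\le\Delta+H(\nu|\mu)\,.
$$
\end{Lemma}

\begin{proof}
Work first in a box of large finite height, and extend $\nu$ to it by the
conditional law of $\mu$. Order the sites and attach independent uniform
variables $U_v\in[0,1]$ to them. Sample $\sigma,g_1,\dots,g_{m-1}$ site by
site. In each of them the spin at $v$ is $+1$ when $U_v$ is less than its
conditional probability of being $+1$, given the earlier spins of the same
configuration. The $g_j$ are ordered by the monotonicity of the Ising model.
So $\sigma_1,\dots,\sigma_m$ is the increasing rearrangement of these $m$
configurations at each site. The same rearrangement turns their boundary
conditions into the $\eta_{a_j}$.

On a bond, the number of disagreements among the sorted configurations is
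the absolute difference between the numbers of plus spins at its two ends.
No arrangement has fewer. Thus sorting does not increase the total energy.

Given all earlier spins of all configurations, the spins at $v$ are decided
by $m$ thresholds for $U_v$. The sorted spins are decided by the same
thresholds in increasing order. The sum of their $m$ conditional Shannon
entropies is therefore unchanged. Conditioning $\sigma_j(v)$ only on the
earlier spins of $\sigma_j$ can only increase its entropy. Summing over $v$,
$$
\sum_j\Sh(\sigma_j)\ge\Sh(\sigma)+\sum_j\Sh(g_j)\,,
$$
where $\Sh$ is the Shannon entropy.

For any law, mean energy minus entropy equals the entropy relative to the
Gibbs measure minus the logarithm of the partition function. This proves the
inequality at finite height. Restriction to $\Lambda$ does not increase its
left side. Finally, take a limit of the couplings on $\Lambda$ as the height
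tends to infinity.
\end{proof}

\subsection{The entropy of the steps}

\begin{Lemma}\label{ent}
Under $\nu$, the expected number of layers that are not $4$-regular is
$o(m)$. Take the increments \eqref{incr} for $n$ consecutive values of $j$
and $k$ consecutive values of $i$, with the offset and the location of the
block chosen uniformly. Every limit of their law in $[-\infty,\infty]^{nk}$
has entropy at most $nk\delta\Delta_*$ relative to independent centered
Gaussians of variance $\delta$.
\end{Lemma}

\begin{proof}
Pass to a convergent subsequence, and choose a partition whose dividing
points are not atoms of the limiting law of an increment. Fix the offset and
let $Y$ be the array of all labels of $\sigma$. Apply Lemma \ref{sort} to
each conditional law $\nu(\,\cdot\,|Y=y)$, obtaining laws $\nu_j^y$, and
average over $y$:
\begin{equation}\label{cond}
\sum_j\E H(\nu_j^Y|\mu_j)\le\Delta+H(\nu|\mu)+\Sh(Y)\,.
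\end{equation}
In the averaged coupling, $\sigma$ has law $\nu$ and $g_j$ has law
$\mu_j^\flat$.

The right side of \eqref{cond} is $O(mM)$. For any laws $P',P$ and any event
$A$,
$$
P'(A)\log\frac1{P(A)}\le H(P'|P)+\log2\,.
$$
So by Proposition \ref{one}, layer $j$ of $\sigma_j$ is $2$-regular for all
but an expected $O(m/\log L)$ values of $j$. In this layer $\sigma$ and
$\sigma_j$ agree unless $g_{j-1}=+1$ or $g_j=-1$. They agree, therefore,
outside the shadows of the noise of these two flat configurations. Lemmas
\ref{dil} and \ref{quiet} now give the first assertion.

They also show that, for all but an expected $o(mM)$ pairs $(j,i)$, the rows
$(t_i,j)$ of $\sigma$ and $\sigma_j$ are $4$-sharp at the same point. Their
positions then differ by at most $2r$. Let $Y'_j$ be the labels of layer $j$
of $\sigma_j$. From here on, error terms are averaged over the offset. By
the choice of the partition, $Y'_{j,i}\ne Y_{j,i}$ for an expected $o(mM)$
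pairs. Fano's inequality gives $\sum_j\Sh(Y_j'|Y)=o(mM)$.

Passing from spins to labels does not increase relative entropy. So, by
Proposition \ref{one}, the left side of \eqref{cond} is at least
$$
\sum_j\Big(-\Sh(Y'_j|Y)-\E\log\gamma(Y_j')\Big)-o(mM)
=-\E\log\gamma(Y)-o(mM)\,.
$$
Subtracting $\Sh(Y)$, we obtain
$$
H(\text{law of }Y\,|\,\gamma)\le\Delta+o(mM)=(\delta\Delta_*+o(1))\,mM\,.
$$
Entropy relative to $\gamma$ is superadditive and convex. The labels of a
uniformly placed block therefore have relative entropy at most
$nk\delta\Delta_*+o(1)$. Pass to the limit, and then refine the partition.
\end{proof}

\subsection{Order and density}

Because of overhangs, the steps $X_j$ need not be ordered, and the bound on
their mean gap requires an argument.

\begin{Lemma}\label{order}
Let $G=(X_{j+1}(t)-X_j(t))/L$ at a uniformly chosen $(t,j)$. For every fixed
$p>0$,
$$
\E_\nu\min(G_+,p)\le1+o(1)\,,\qquad\E_\nu\min(G_-,p)=o(1)\,.
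$$
\end{Lemma}

\begin{proof}
Extend $\nu$ to all spins and decorations by the conditional law of $\mu$.
This does not change the relative entropy. We use twice the inequality
$\E_\nu W\le\log\E_\mu e^W+H(\nu|\mu)$.

Each component of $\Gamma$ contains one of the $2m$ endpoints of half-lines.
So Lemma \ref{count} gives $\sum w(\Gamma)e^{\chi(\Gamma)}\le C^m$. By
\eqref{tau} and Proposition \ref{trial}, $Z/Z^\flat\ge e^{-O(mN)}$. Hence
\eqref{second} yields
\begin{equation}\label{exc}
\E_\nu\chi(\Gamma)=O(mN)\,.
\end{equation}
Next, let $q$ be the number of layers that are not quiet for the noise.
Lemma \ref{quiet} gives $\E_\mu L^{Mq}\le2^m$, so $\E_\nu q=o(m)$. Combine
this with Lemma \ref{ent} and average over the offset. For all but an
expected fraction $o(1)$ of the pairs $(t,j)$, the rows $(t,j)$ and
$(t,j+1)$ of $\sigma_\Gamma$ are $5$-sharp at points $x$ and $x'$ within $r$
of $X_j(t)$ and $X_{j+1}(t)$.

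Take such a pair, and let $c_j$ be the number of sign changes in the row
$(t,j)$ of $\sigma_\Gamma$. Between $x$ and $x'$, both rows agree with their
clean rows at no fewer than
\begin{equation}\label{plaq}
\min(|x'-x|,\,pL)-(c_j+c_{j+1}+2)\,r
\end{equation}
places. Indeed, if $|x'-x|\le L^2$, then every run of wrong spins there is
shorter than $r$, and row $j$ has at most $c_j+1$ such runs. If
$|x'-x|>L^2$, then both rows are correct at half of the places or more.

Each of these places carries a horizontal plaquette between layers $j$ and
$j+1$. It has the plus spin below if $x<x'$ and above if $x>x'$. Let
$\chi_t$ be the excess of $\Gamma$ in the cells that meet $\{t\}\times\R$.
At time $t$ there are at most $N^2+\chi_t$ plaquettes of the first kind and
at most $\chi_t$ of the second, and $\sum_jc_j\le\chi_t$. Sum \eqref{plaq}
over the pairs of each kind and divide by $mNL$. The lemma follows from
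\eqref{exc}, since $N^2\sim mL$ and $r=o(L)$.
\end{proof}

\subsection{Passing to the limit}

Consider \eqref{resc} under $\nu$, seen from a uniformly chosen $(t,j)$. By
Lemma \ref{ent}, its increments over a rescaled time $\delta$ are tight, and
their limits tend to $0$ in probability with $\delta$. A lag $o(L^2)$ is a
difference of two lags of rescaled length $\delta+o(1)$, for any $\delta>0$.
So increments over such lags vanish in probability, and the rounding in
\eqref{resc} has no effect. By Lemma \ref{order} the gaps are tight, and
their limits are nonnegative with mean at most $1$.

Take a subsequential limit on a countable group of times that contains
$\mathbb Q$ and the times occurring in $f$. It is invariant under shifts,
since $(t,j)$ was uniform. Lemma \ref{ent}, applied to finer and finer dyadic
grids, bounds the relative entropy of the increments of $n$ paths on a dyadic
interval of length $T$ by $nT\Delta_*$. In particular, their law is
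absolutely continuous with respect to the Wiener measure. The paths thus
extend continuously from the dyadic times. By continuity in probability, the
extension agrees with the limit at the other times of the group.

We have obtained a stationary ensemble with mean gap at most $1$ and
$h\le\Delta_*\le\pi^2/6$. By Theorem \ref{t3} it is the Dyson ensemble, and
$\Delta_*=\pi^2/6$. This proves Proposition \ref{main}, and with it Theorem
\ref{t1}. \qed

\section{Proof of Theorem \ref{t2}}\label{s_t2}

\subsection{Strategy}

Suppose the theorem fails. After a possible change of sign of $f$, there is
a sequence with $L\to\infty$, with $R$ as large as we wish in terms of $L$,
and with Gibbs measures $\pi$ in $Q$, for which the event
$$
\mathcal E=\big\{\#\{\bar\sigma\ne\eta\}\le L^{-7}R^3,\ \
\av{f}_{\bar\sigma}>\Dy f+\alpha\big\}
$$
has probability at least $\frac12\exp(-L^{-4}R^2)$. We will implant many
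such cubes into a sample of $\mu$, at an entropy cost too small to be
consistent with Proposition \ref{main}.

Take $N$ large in terms of $R$. Choose translates $Q_1,\dots,Q_q$ of $Q$
centered on the graph of $a$, over the part of $V$ where the truncation is
inactive. Their projections can be taken disjoint and covering all but
$o(N^3)$ sites of $V$. Put into each cube an independent sample of
$\pi(\,\cdot\,|\mathcal E)$, and call their union $\sigma$. Independently,
let $\sigma'$ have law $\mu(\,\cdot\,|\cF)$. By Propositions \ref{trial} and
\ref{main},
\begin{equation}\label{flat}
-\log\mu(\cF)=o(\cA)\,.
\end{equation}

Let $\bar\sigma'$ be $\sigma'$ with its bubbles erased, and let $\cD$ be the
set where $\bar\sigma$ or $\bar\sigma'$ differs from $\eta_a$. In a given
column, the interface of $\sigma'$ deviates from $a$ by at most $O(r)$ plus
the total excess of the defects that meet or surround the column. The latter
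has bounded mean. For large $R$, therefore,
\begin{equation}\label{D}
\E|\cD\cap Q_k|\le2L^{-7}R^3\,,\qquad \E|\cD|=O(L^{-7}RN^3)\,.
\end{equation}
Let $\cN$ be the set of sites enclosed by an erased contour of $\sigma$ or
$\sigma'$. Outside $\cD\cup\cN$ both configurations equal $\eta_a$. Given
$\bar\sigma$ and $\bar\sigma'$, the erased contours form independent
hard-core gases with activity $e^{-\beta}$ per plaquette. Summing over chains
of contours, a path in $\cN$ of diameter $\ell$ starts at a given site with
conditional probability at most $e^{-\ell}$.

\subsection{Swapping}

Fix a cube, with the origin at its center, and let
$\Sigma_\rho=\{|v|_\infty=\rho\}$. For a set $A\subset\Sigma_\rho$, let $U$
be the union of those nearest-neighbor components of
$\{\sigma\ne\sigma'\}\setminus A$ that meet $\{|v|_\infty\le\rho\}$. Call
$(\rho,A)$ \emph{admissible} if $U$ avoids $\Sigma_R$. In that case we may
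exchange $\sigma$ and $\sigma'$ on $U$. The exchange preserves the set of
disagreements, so it is an involution. It changes the total energy only on
bonds at $A$, and by at most $12\beta|A|$.

Let $A_\rho$ consist of the sites of $\Sigma_\rho$ joined to
$\cD\cup\Sigma_R$ by a path in the cube, possibly of length zero, whose sites
other than the last lie in $\cN$. A path of disagreements from $\Sigma_\rho$
to $\Sigma_R$ must start in $A_\rho$, so $(\rho,A_\rho)$ is admissible. By
\eqref{D} and the exponential decay of paths in $\cN$, the average of
$\E|A_\rho|$ over
$$
R-R/L\le\rho\le R-R/(2L)
$$
is $O(L^{-6}R^2)$. With probability $1-O(1/L)$, some such $\rho$ has
$|A_\rho|\le L^{-5}R^2$. Perform the exchange for the first such $\rho$ in
every cube where there is one. Let $\sigma^*$ be the resulting configuration
in $V\times\Z$ and $\nu$ its law.

In one cube there are $\exp O(L^{-5}R^2\log L)$ possible involutions, and
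each changes the Gibbs weight by a factor $\exp O(L^{-5}R^2)$. Before the
exchanges, the joint law has density at most
$\mu(\cF)^{-1}\pi(\mathcal E)^{-q}$ with respect to
$\mu\otimes\pi^{\otimes q}$. After them, the density is at most
$\mu(\cF)^{-1}\exp(2qL^{-4}R^2)$. The same bound holds for $d\nu/d\mu$.
Since $qR^2\le N^3$, \eqref{flat} gives $H(\nu|\mu)=o(\cA)$. By Proposition
\ref{main},
\begin{equation}\label{star}
\E\av{f}_{\sigma^*}\to\Dy f\,.
\end{equation}

\subsection{Matching the steps}

Choose a row $(t,j)$ of $\Lambda$ uniformly, and let $x_0$ be its position in
$\eta_a$. The following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(i)] The site $(t,x_0,j)$ lies at depth at least $2R/L$ in a cube where
the exchange was performed.
\item[(ii)] The row contains fewer than $R/(10L)$ sites of $\cD$.
\item[(iii)] The row of $\sigma^*$ is $4$-sharp at some $x$, and the shadows
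of the erased contours of $\sigma$ and of $\sigma'$ are both sparse near $x$.
\end{enumerate}
Here (ii) follows from \eqref{D}. Statement (iii) follows from Lemmas
\ref{ent} and \ref{quiet}, because the vertical plaquettes of each family of
erased contours are dilute.

If $|x-x_0|\ge r$, then by (iii) at least $14/20$ of the sites between $x$
and $x_0$ belong to $\cD$. So (ii) gives $|x-x_0|\le R/(5L)$. By (ii) again,
the position $X$ of the row of $\bar\sigma$ within the cube satisfies
$|X-x_0|\le R/(5L)$. By (i), the interval between $x$ and $X$ lies strictly
inside $\Sigma_\rho$, where $\sigma^*=\sigma$. On this interval, therefore,
$\bar\sigma$ differs from the clean row with position $x$ only within five
sets that are sparse near $x$. This forces $|X-x|<r$.

Thus, with probability $1-o(1)$, the step of $\sigma^*$ in our row is within
$2r$ of the step of $\bar\sigma$ in the cube. For large $R$, the finitely
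many rows on which $f$ depends belong to the same cube with probability
$1-o(1)$. As $f$ is bounded and Lipschitz and every cube satisfies
$\mathcal E$,
$$
\E\av{f}_{\sigma^*}\ge\Dy f+\alpha-o(1)\,.
$$
This contradicts \eqref{star}. \qed

\end{document}
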